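\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{On automorphisms of locally finite fields and arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\theo}{Th}
\DeclareMathOperator{\id}{id}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

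\begin{document}

\begin{abstract}
\begin{enumerate}
\item
We prove that the set of sentences true in $(\overline{\F}_q,\sigma)$ for all $\sigma\in\Gal(\F_q)$ is $\Pi^1_1$-complete, and hence undecidable.

\item
We show that $(\Fb,\sigma)$ interprets arithmetic if $\sigma\in\Gal(\F_p)=\Zh$ is not an integer, but is rational at one prime. If $\sigma\neq\id$ has an infinite fixed field, it suffices that $\sigma$ acts on the $\ell$-power roots of unity by an algebraic number, for one prime $\ell\neq p$. In both cases we determine all definable relations.

\item
A proper subfield of $\Fb$, expanded by an automorphism of infinite order with an infinite fixed field, always interprets arithmetic.

\item
We do not settle the case of a Haar random $\sigma$. We show that its genericity would imply that $2^n+5$ is composite for almost all $n$.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}
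The subject of this paper is the decision problem for algebraic closures with distinguished Galois automorphisms. If only fixed fields are considered, the answers are positive. Ax decided the theory of finite fields (\cite{Ax}), and Jarden and Kiehne decided the theory of the fixed fields of almost all $e$-tuples from $\Gal(\Q)$ (\cite{JK}). Naming the automorphisms changes the picture. Cherlin and Jarden proved that if $K$ is an infinite finitely generated field and $e\geqslant 2$, then the theory of almost all structures $(\overline{K},\sigma_1,\ldots,\sigma_e)$ is undecidable (\cite{CJ}, see also Chapter 29 in \cite{FrJa}).

Their theorem needs an infinite ground field and at least two automorphisms. We work in the opposite situation, with a finite ground field and one automorphism. Here the known results point towards decidability. The theory ACFA of generic automorphisms is decidable and its completions are supersimple (\cite{Mac}, \cite{CH}). Hrushovski proved that ACFA is the asymptotic theory of the Frobenius automorphisms, and that $(\Fb,\sigma)$ is a model of ACFA for comeagre many $\sigma$ (\cite{Hr}).

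For a finite field $\F_q$ and $e\geqslant 1$, consider the following two statements:
\begin{enumerate}
\item[(A$_{q,e}$)] the theory of \emph{all} $(\overline{\F}_q,\bar\sigma)$, where $\bar\sigma\in\Gal(\F_q)^e$, is decidable,
\item[(AA$_{q,e}$)] the theory of \emph{almost all} of them, for the Haar measure, is decidable.
\end{enumerate}
As far as we know, neither was settled for $e=1$. We show that A$_{q,e}$ fails for all $q$ and $e$, and we find the exact complexity of the theory:

\begin{center}
\begin{tabular}{r|l}
automorphisms of $\overline{\F}_q$ & their common theory \\ \hline
large powers of the Frobenius & decidable, by \cite{Hr} \\
comeagre many & decidable, by \cite{Hr} \\
all & $\Pi^1_1$-complete, Theorem \ref{thm.all} \\
almost all & not settled, see Section \ref{sec.almost}
\end{tabular}
\end{center}

Our main result about individual automorphisms is Theorem \ref{thm.main}. Write $\sigma=\varphi^{\alpha}$, where $\varphi$ is the Frobenius map and $\alpha\in\Zh=\prod_{\ell}\Z_{\ell}$. If $\alpha\notin\Z$ and one component $\alpha_\ell$ is rational, then the finite sets are uniformly definable in $(\Fb,\sigma)$, so this structure interprets arithmetic. The second part of the theorem reaches some $\sigma$ for which all the fields $\Fix(\sigma^b\varphi^{-a})$ are pseudofinite, as they are in ACFA. The theory of $(\Fb,\sigma)$ always computes $\alpha$, so its undecidability for non-computable $\alpha$ is trivial. The point is that our conclusion holds for computable $\alpha$ as well, and that it is uniform enough to give Theorem \ref{thm.all}.

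Other negative results on difference fields concern different classes. Zou found the strict order property and TP$_2$ in certain ultraproducts of finite difference fields (\cite{Zou}). Beyarslan and Kowalski study the existence of model companions for automorphisms of PAC fields (\cite{BK1}, \cite{BK2}). Two of our tools are old. Passing from uniformly definable finite sets to arithmetic is a standard route to undecidability (compare \cite{CJ}). Using Kummer covers to prescribe the behaviour of several translates of one element goes back to Duret (\cite{Duret}).

The new step is a definition of the relation ``$x$ and $y$ lie in the same $\sigma$-orbit''. In Section \ref{sec.finite} we show that this relation already yields all finite sets. In Section \ref{sec.orbits} we define it from a linear or monomial difference equation which is not always solvable. Section \ref{sec.main} contains the main theorems, and Section \ref{sec.almost} explains why AA$_{q,1}$ looks hard.

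\section{Basics}\label{sec.basics}
\subsection{Preliminaries and conventions}
A \emph{difference field} is a field with an automorphism, considered in the language of rings with one additional function symbol. The word ``definable'' always means ``definable without parameters''. Statements labelled ``Fact'' are quoted from the literature.

Let $(K,\tau)$ be a difference field. We write $\Fix(\tau)$ for its fixed field, and $x\sim y$ if $y=\tau^i(x)$ for some $i\in\Z$.

We fix a prime $p$ and put $\varphi(x):=x^p$. The map $\alpha\mapsto\varphi^{\alpha}$ identifies $\Zh$ with $\Gal(\F_p)$, and $\alpha_\ell\in\Z_\ell$ is the component of $\alpha$ at a prime $\ell$. For $\ell\neq p$, an automorphism $\sigma$ of $\Fb$ acts on the group $\mu_{\ell^\infty}$ of $\ell$-power roots of unity by an exponent $\chi_\ell(\sigma)\in\Z_\ell^{\times}$.

\begin{definition}
\begin{enumerate}
\item A difference field $(K,\tau)$ is \emph{properly periodic} if every $\tau$-orbit is finite, $\tau$ has infinite order and $\Fix(\tau)$ is infinite.

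\item A structure $M$ \emph{defines its finite sets} if for every $k\geqslant 1$ there is a parameter-free formula $\Phi_k(\bar v,\bar b)$ such that the sets $\Phi_k(M,\bar b)$, for $\bar b$ from $M$, are exactly the finite subsets of $M^k$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem.periodic}
Let $(K,\tau)$ be properly periodic and let $F:=\Fix(\tau)$.
\begin{enumerate}
\item The extension $K/F$ is algebraic of infinite degree. Each finite subextension is Galois, with Galois group generated by the restriction of $\tau$.
\item The orbit of $x\in K$ is the set of roots of its minimal polynomial over $F$. If this orbit has $n$ elements, then $F(x)=\Fix(\tau^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be generated over $F$ by finitely many orbits. Then $\tau|_L$ has finite order and fixed field $F$. By Artin's theorem, $L/F$ is Galois with group generated by $\tau|_L$. The field $K$ is the directed union of such fields $L$, so the Galois correspondence gives everything except $[K:F]=\infty$. This holds because $\tau$ has infinite order.
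\end{proof}

\begin{remark}\label{rem.sizes}
Let $\tau=\varphi^{\beta}$. An element of degree $N$ over $\F_p$ has a $\tau$-orbit of size $N/\gcd(N,\beta \bmod N)$. Hence, for a prime $r$, the following holds in $\Fb$.
\begin{enumerate}
\item If $\beta_r=0$, then all orbit sizes are prime to $r$, and $\Fix(\tau)$ contains $\F_{p^{r^j}}$ for every $j$.
\item If $\beta_r\neq 0$, then every power of $r$ is the size of an orbit.
\end{enumerate}
Since $\Zh$ is torsion-free, every $\tau\neq\id$ has infinite order. Finally, if $b\alpha=a$ for some integers $a$ and $b\geqslant 1$, then reduction modulo $b$ gives $b\mid a$, so $\alpha\in\Z$.
\end{remark}

\subsection{Quoted facts}

\begin{fact}[Chapter VI in \cite{Lang}]\label{fact.galois}
Let $L/F$ be a finite Galois extension.
\begin{enumerate}
\item Every $F$-linear map $L\to F$ has the form $u\mapsto\Tr_{L/F}(zu)$ for a unique $z\in L$.
\item There is $x\in L$ whose conjugates form an $F$-basis of $L$.
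\item If $\tau$ generates $\Gal(L/F)$, then $\ker\Tr_{L/F}=\{\tau(z)-z\;|\;z\in L\}$.
\end{enumerate}
\end{fact}

The next fact is a form of Weil's Riemann hypothesis for curves. The sum in it is the linear coefficient of a Dirichlet $L$-polynomial of degree less than $D$.

\begin{fact}[Weil; see \cite{Rosen}, \cite{Wan}]\label{fact.weil}
Let $k$ be a field with $Q$ elements and let $M\in k[T]$ have degree $D\geqslant 1$. If $\psi$ is a non-trivial complex character of $(k[T]/M)^{\times}$, extended by $0$ to non-units, then
$$\Big|\sum_{t\in k}\psi(T-t)\Big|\leqslant (D-1)\sqrt{Q}.$$
\end{fact}

\begin{fact}[see \cite{Halpern} for a stronger statement]\label{fact.pi11}
The set of first order sentences which hold in $(\N,+,\cdot,X)$ for every $X\subseteq\N$ is $\Pi^1_1$-complete.
\end{fact}

\section{From orbits to arithmetic}\label{sec.finite}
We first recall how finite sets give arithmetic, in the form needed later.

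\begin{lemma}\label{lem.arithmetic}
Assume that an infinite structure $M$ defines its finite sets. Then $M$ interprets $(\N,+,\cdot)$, by formulas depending only on $\Phi_1$, $\Phi_2$ and $\Phi_3$. Under this interpretation, cardinality is a definable function on every definable family of finite subsets of $M$. Moreover, one can quantify over finite partial functions $M\to\N$.
\end{lemma}

\begin{proof}
Let a tuple $\bar b$ represent the number $|\Phi_1(M,\bar b)|$. Two tuples represent the same number if and only if some finite subset of $M^2$ is a bijection between their sets. Addition is defined by disjoint unions. For multiplication we say that some finite subset of $M^3$ is the graph of a bijection $S\times S'\to S''$. The cardinality of a finite set $S\subseteq M$ is represented by any $\bar b$ with $\Phi_1(M,\bar b)=S$. A finite partial function $M\to\N$ is given by a finite subset of $M^{1+|\bar b|}$.
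\end{proof}

\begin{prop}\label{prop.finite}
Let $(K,\tau)$ be properly periodic. If $\sim$ is definable, then $(K,\tau)$ defines its finite sets. The formula $\Phi_k$ depends only on $k$ and on the formula defining $\sim$.
\end{prop}

\begin{proof}
Put $F:=\Fix(\tau)$. We use Lemma \ref{lem.periodic} without further mention.

\medskip
\noindent\underline{Orbits of pairs}

We claim that $(x',y')$ lies in the $\tau$-orbit of $(x,y)$ if and only if
$$x+ty\sim x'+ty'\quad\text{for all }t\in F.$$
Necessity is clear. Conversely, choose $n\geqslant 1$ such that $\tau^n$ fixes $x$ and $y$. For each $t\in F$ there is $0\leqslant i<n$ with
$$\tau^i(x)+t\tau^i(y)=x'+ty'.$$
As $F$ is infinite, one $i$ works for two different values of $t$. For this $i$ we get $\tau^i(x)=x'$ and $\tau^i(y)=y'$.

\medskip
\noindent\underline{Finite extensions of $F$}

We have $y\in F(x)$ if and only if every power of $\tau$ fixing $x$ also fixes $y$. This says that $(x,y)$ is the only pair in its orbit with first coordinate $x$. By the previous step, the relation ``$y\in F(x)$'' is definable.

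\medskip
\noindent\underline{Kernels of traces}

For $x\in K$ and $w\in F(x)$, put $L:=F(x)$, $E:=F(w)$ and
$$D(x):=\{\tau(z)-z\;|\;z\in L\},\qquad N(x,w):=\{u\in L\;|\;uE\subseteq D(x)\}.$$
Both families are definable. By Fact \ref{fact.galois}.(3), $D(x)=\ker\Tr_{L/F}$. For $u\in L$ and $s\in E$ we have
$$\Tr_{L/F}(us)=\Tr_{E/F}\big(s\Tr_{L/E}(u)\big).$$
Hence Fact \ref{fact.galois}.(1) gives $N(x,w)=\ker\Tr_{L/E}$.

\medskip
\noindent\underline{The formula $\Phi_k$}

Let $\bar b=(x,w,e,z_0,\ldots,z_k)$. The formula $\Phi_k(a_1,\ldots,a_k,\bar b)$ is the conjunction of the following conditions:
\begin{itemize}
\item $w,e,z_0,\ldots,z_k\in F(x)$, $e\notin N(x,w)$ and $a_1,\ldots,a_k\in F(w)$,
\item there is $y\sim x$ such that $z_0y\in D(x)$ and $z_jy-a_je\in N(x,w)$ for $1\leqslant j\leqslant k$.
\end{itemize}
Given the first condition, $z_jy-a_je\in N(x,w)$ means that
$$a_j=\Tr_{L/E}(z_jy)/\Tr_{L/E}(e).$$
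So each $y$ contributes at most one tuple, and $\Phi_k(K,\bar b)$ is finite for every $\bar b$.

\medskip
\noindent\underline{Every finite set occurs}

Let $A=\{\bar a^{(1)},\ldots,\bar a^{(m)}\}\subseteq K^k$. Choose $w$ such that $E:=F(w)$ contains all coordinates of these tuples. Choose a finite extension $L\subseteq K$ of $E$ with $[L:E]\geqslant m$. By Fact \ref{fact.galois}.(2), there is $x\in L$ whose orbit $O$ is an $F$-basis of $L$. In particular, $L=F(x)$.

The set $O$ spans $L$ over $E$, so it contains $E$-linearly independent elements $y_1,\ldots,y_m$. By Fact \ref{fact.galois}.(1) for $L/E$, there are $e,z_1,\ldots,z_k\in L$ with
$$\Tr_{L/E}(e)=1,\qquad \Tr_{L/E}(z_jy_i)=a^{(i)}_j\quad\text{for all }i,j.$$
By the same fact for $L/F$, there is $z_0\in L$ such that $\Tr_{L/F}(z_0y)$ equals $0$ for $y\in\{y_1,\ldots,y_m\}$ and equals $1$ for all other $y\in O$. For this choice of $\bar b$ we obtain $\Phi_k(K,\bar b)=A$.
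\end{proof}

\section{Definable orbits}\label{sec.orbits}
In this section $(K,\tau)$ is \textbf{properly periodic}, $K$ is a \textbf{subfield of $\Fb$}, and $F:=\Fix(\tau)$. We compare $x$ and $y$ through their translates by elements of $F$.

\subsection{Additive equations}

\begin{lemma}\label{lem.additive}
Assume that all orbit sizes are prime to $p$. Then $x\sim y$ if and only if
$$\big(\forall t\in F\setminus\{x,y\}\big)\,(\exists z)\;\Big(\tau(z)-z=\frac{1}{t-y}-\frac{1}{t-x}\Big).$$
\end{lemma}

\begin{proof}
If $y=\tau^i(x)$ with $i\geqslant 0$, put $u:=1/(t-x)$ and $z:=\sum_{j<i}\tau^j(u)$.

For the converse, define
$$S(u):=\frac{1}{n}\sum_{j<n}\tau^j(u),$$
where $n\geqslant 1$ is any integer prime to $p$ with $\tau^n(u)=u$. The value does not depend on $n$. The map $S$ is additive and $S\circ\tau=S$, so $S$ vanishes on all elements $\tau(z)-z$. Let $O_x$ and $O_y$ be the orbits of $x$ and $y$. The displayed condition gives
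$$\frac{1}{|O_x|}\sum_{x'\in O_x}\frac{1}{t-x'}=\frac{1}{|O_y|}\sum_{y'\in O_y}\frac{1}{t-y'}$$
for infinitely many $t$. Thus the two sides are equal as rational functions of $t$. Comparing their poles, we get $O_x=O_y$.
\end{proof}

\subsection{Multiplicative equations}
Here we need to know that the translates of non-conjugate elements are independent.

\begin{lemma}\label{lem.independent}
Let $x\not\sim y$ and $m\geqslant 1$. There is a finite field $k_0\subseteq F$ such that every finite field $k$ with $k_0\subseteq k\subseteq F$ has the following properties.
\begin{enumerate}
\item The degrees $[k(x):k]$ and $[k(y):k]$ are the orbit sizes of $x$ and $y$.
\item If $A$ is a quotient of $k(x)^{\times}\times k(y)^{\times}$ with $|A|\leqslant m$, then every element of $A$ is the image of $(x-t,y-t)$ for some $t\in k\setminus\{x,y\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\neq g$ be the minimal polynomials of $x$ and $y$ over $F$, and put $D:=\deg(fg)$. Take $k_0$ containing their coefficients and such that $|k_0|>(mD)^2$. Then $f$ and $g$ are irreducible over $k$, which proves (1).

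We have $k[T]/(fg)\cong k(x)\times k(y)$, where $T-t$ corresponds to $(x-t,y-t)$. Put $Q:=|k|$. By the orthogonality of the characters of $A$ and Fact \ref{fact.weil}, the number of $t\in k\setminus\{x,y\}$ with a prescribed image in $A$ is at least
$$\frac{1}{|A|}\Big(Q-2-(m-1)(D-1)\sqrt{Q}\Big).$$
This is positive, because $\sqrt{Q}>mD$ and $D\geqslant 2$.
\end{proof}

\begin{lemma}\label{lem.norm}
Let $\ell\neq p$ be a prime. Assume that $F$ contains the $\ell$-th roots of unity and that all orbit sizes are prime to $\ell$. Then $x\sim y$ if and only if
$$\big(\forall t\in F\setminus\{x,y\}\big)\,(\exists z\neq 0)\;\Big(\frac{\tau(z)}{z}=\frac{y-t}{x-t}\Big).$$
\end{lemma}

\begin{proof}
If $y=\tau^i(x)$ with $i\geqslant 0$, take $z:=\prod_{j<i}\tau^j(x-t)$.

For the converse, let $u_{(\ell)}$ denote the $\ell$-primary component of $u$ in the torsion group $K^{\times}$. Over a field containing the $\ell$-th roots of unity, any element of $\mu_{\ell^\infty}$ has $\ell$-power degree. Therefore
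\begin{equation}\tag{$\ast$}
\text{an extension of such a field of degree prime to $\ell$ adds no element of $\mu_{\ell^\infty}$.}
\end{equation}
Applying $(\ast)$ to $F(z)/F$, we see that $z_{(\ell)}\in F$, so $(\tau(z)/z)_{(\ell)}=1$. Hence the condition in the lemma implies that
$$(x-t)_{(\ell)}=(y-t)_{(\ell)}\quad\text{for all }t\in F\setminus\{x,y\}.$$

Suppose that $x\not\sim y$. Take $k$ as in Lemma \ref{lem.independent} for $m=\ell^2$, containing the $\ell$-th roots of unity. By $(\ast)$, the groups $k(x)^{\times}$ and $k(y)^{\times}$ have the same Sylow $\ell$-subgroup $C$, which is cyclic and non-trivial. By Lemma \ref{lem.independent}.(2), there is $t$ such that $x-t$ is an $\ell$-th power in $k(x)$, while $y-t$ is not an $\ell$-th power in $k(y)$. Then $(y-t)_{(\ell)}$ generates $C$ and $(x-t)_{(\ell)}$ does not, a contradiction.
\end{proof}

The last test puts no restriction on the orbit sizes. For $P=\sum_i m_iX^i\in\Z[X]$ and $z\in K^{\times}$, we write $z^{P(\tau)}:=\prod_i\tau^i(z)^{m_i}$.

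\begin{lemma}\label{lem.algebraic}
Let $K=\Fb$ and let $\ell\neq p$ be a prime. Assume that $F$ contains the $\ell$-th roots of unity, and that $\chi_\ell(\tau)$ is algebraic over $\Q$ but is not a root of unity. Let $P\in\Z[X]$ be irreducible over $\Q$ with $P(\chi_\ell(\tau))=0$, and put $H:=\{z^{P(\tau)}\;|\;z\in K^{\times}\}$. Then $x\sim y$ if and only if
$$\big(\forall t\in F\setminus\{x,y\}\big)\;\big(x-t\in H\;\leftrightarrow\;y-t\in H\big).$$
\end{lemma}

\begin{proof}
The condition is necessary, since $\tau(H)=H$.

For the converse, let $R$ be the set of primes $r\neq p$ such that $P(\chi_r(\tau))=0$. Note that $\ell\in R$. The group $K^{\times}$ is the direct sum of the groups $\mu_{r^\infty}\cong\Q_r/\Z_r$ for $r\neq p$. On $\mu_{r^\infty}$, the map $z\mapsto z^{P(\tau)}$ raises to the power $P(\chi_r(\tau))$. So it is trivial if $r\in R$, and onto otherwise. Thus $H$ consists of the elements whose order has no prime factor in $R$.

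\medskip
\noindent\textbf{Claim:} For every $n\geqslant 1$ there is $c\geqslant 1$ such that $[k'^{\times}:k'^{\times}\cap H]\leqslant c$ for all finite fields $k'\subseteq\Fix(\tau^n)$.

\noindent\textit{Proof of the claim:} The polynomials $P$ and $X^n-1$ are coprime in $\Q[X]$, so the ideal which they generate in $\Z[X]$ contains an integer $c\geqslant 1$. Let $z\in k'^{\times}$ have all prime factors of its order in $R$. Then $z^{P(\tau)}=1$ and $\tau^n(z)/z=1$, so $z^c=1$. There are at most $c$ such elements, and they form a complement of $k'^{\times}\cap H$ in $k'^{\times}$. This proves the claim.

\medskip
Suppose that $x\not\sim y$. Choose $n$ such that $\tau^n$ fixes $x$ and $y$, and let $c$ be given by the claim. Take $k$ as in Lemma \ref{lem.independent} for $m=c^2$, containing the $\ell$-th roots of unity. Put
$$A:=k(x)^{\times}/\big(k(x)^{\times}\cap H\big)\;\times\;k(y)^{\times}/\big(k(y)^{\times}\cap H\big).$$
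We have $|A|\leqslant c^2$. The second factor is non-trivial, because an element of order $\ell$ does not belong to $H$. By Lemma \ref{lem.independent}.(2), there is $t\in F\setminus\{x,y\}$ with $x-t\in H$ and $y-t\notin H$.
\end{proof}

\section{Automorphisms which interpret arithmetic}\label{sec.main}
\subsection{A single automorphism}

\begin{theorem}\label{thm.main}
Let $\sigma=\varphi^{\alpha}$, where $\alpha\in\Zh\setminus\Z$. Assume that one of the following holds.
\begin{enumerate}
\item There is a prime $\ell$ (possibly $\ell=p$) such that $\alpha_\ell\in\Q$.
\item There is a prime $\ell\neq p$ such that $\chi_\ell(\sigma)$ is algebraic over $\Q$, and $\Fix(\sigma^b\varphi^{-a})$ is infinite for some integers $a$ and $b\geqslant 1$.
\end{enumerate}
Then $(\Fb,\sigma)$ defines its finite sets and interprets $(\N,+,\cdot)$.
\end{theorem}

\begin{proof}
In case (1), write $\alpha_\ell=a/b$ with $b\geqslant 1$. In case (2), take $a$ and $b$ from the assumption. In both cases put
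$$\tau:=(\sigma^b\varphi^{-a})^{\ell-1}=\varphi^{\beta},\qquad\beta=(\ell-1)(b\alpha-a).$$
The automorphism $\tau$ is definable in $(\Fb,\sigma)$, and it has infinite order by Remark \ref{rem.sizes}. If $\ell\neq p$, it fixes the $\ell$-th roots of unity. By Proposition \ref{prop.finite} and Lemma \ref{lem.arithmetic}, it is enough to show that $\Fix(\tau)$ is infinite and that the orbit relation of $\tau$ is definable.

Assume first that $\beta_\ell=0$, which is true in case (1). By Remark \ref{rem.sizes}, $\Fix(\tau)$ is infinite and all orbit sizes are prime to $\ell$. We apply Lemma \ref{lem.additive} if $\ell=p$, and Lemma \ref{lem.norm} otherwise.

Assume now that $\beta_\ell\neq 0$, so we are in case (2). The field $\Fix(\tau)$ is infinite, and $\chi_\ell(\tau)=(\chi_\ell(\sigma)^bp^{-a})^{\ell-1}$ is algebraic. If it were a root of unity, then some power $\tau^s$ with $s\geqslant 1$ would fix $\F_p(\mu_{\ell^\infty})$ pointwise. This field contains $\F_{p^{\ell^j}}$ for every $j$, so we would get $s\beta_\ell=0$, a contradiction. Hence Lemma \ref{lem.algebraic} applies.
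\end{proof}

For example, the theorem applies to the automorphism which is the Frobenius map on each $\F_{p^{2^j}}$ and the identity on each $\F_{p^m}$ with $m$ odd. It also shows that the failure of a single linear or monomial axiom of ACFA can be enough.

\begin{cor}
Assume that $\sigma\neq\id$ and that $\Fix(\sigma)$ is infinite. Suppose that one of the equations
$$\sigma(z)-z=a,\qquad z^{P(\sigma)}=a\qquad\big(a\in\Fb^{\times},\;0\neq P\in\Z[X]\big)$$
has no solution in $\Fb$. Then $(\Fb,\sigma)$ interprets $(\N,+,\cdot)$.
\end{cor}

\begin{proof}
The assumptions give $\sigma=\varphi^\alpha$ with $\alpha\notin\Z$. Put $F:=\Fix(\sigma)$. If $\alpha_p\neq 0$, then by Remark \ref{rem.sizes} there is a finite extension $L$ of $F(a)$ with $p\mid[L:F(a)]$. Then $\Tr_{L/F}(a)=0$, so the first equation is solvable by Fact \ref{fact.galois}.(3). If $P(\chi_\ell(\sigma))\neq 0$ for all $\ell\neq p$, then $z\mapsto z^{P(\sigma)}$ is onto on each $\mu_{\ell^\infty}$, so the second equation is solvable. Thus one of the assumptions of Theorem \ref{thm.main} holds.
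\end{proof}

\begin{example}
We construct $\sigma$ such that $(\Fb,\sigma)$ interprets arithmetic, although $\Fix(\sigma^b\varphi^{-a})$ is pseudofinite for all $a\in\Z$ and $b\geqslant 1$.

Fix an odd prime $\ell\neq p$. The closed subgroup of $\Z_\ell^{\times}$ generated by $p^{\ell-1}$ is $1+\ell^m\Z_\ell$ for some $m\geqslant 1$. So there is $\gamma_\ell\in\Z_\ell$ with $(p^{\ell-1})^{\gamma_\ell}=1+p\ell^m$. The integer $1+p\ell^m$ is greater than $1$ and prime to $p$, hence $\gamma_\ell\notin\Q$.

Divide the remaining primes into infinite sets $S_{a,b}$, indexed by $a\in\Z$ and $b\geqslant 1$. For $r\in S_{a,b}$ choose $\gamma_r\in\Z_r\setminus\Q$, requiring $b(\ell-1)\gamma_r\equiv a\pmod r$ whenever $r\nmid b(\ell-1)$. Put $\alpha:=(\ell-1)\gamma$ and $\sigma:=\varphi^{\alpha}$.

Each $b\alpha-a$ is divisible by infinitely many primes and has no zero component. Therefore $\Fix(\sigma^b\varphi^{-a})$ is an infinite algebraic extension of $\F_p$ with absolute Galois group isomorphic to $\Zh$, so it is pseudofinite (\cite{Ax}). On the other hand, $\chi_\ell(\sigma)=1+p\ell^m$, so Theorem \ref{thm.main}.(2) applies.
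\end{example}

We can describe the definable relations completely. Fix a field $\F^{\circ}\cong\Fb$ with universe $\N$ and computable operations, and let $\sigma^{\circ}$ be $\varphi^\alpha$ acting on $\F^{\circ}$. The function $\sigma^\circ$ is Turing equivalent to $N\mapsto\alpha\bmod N$. If $X\subseteq\Fb^m$ is $\Gal(\F_p)$-invariant, then its image $X^{\circ}\subseteq\N^m$ under an isomorphism $\Fb\to\F^{\circ}$ does not depend on the isomorphism.

\begin{cor}\label{cor.definable}
Let $\sigma$ be as in Theorem \ref{thm.main}. A set $X\subseteq\Fb^m$ is definable in $(\Fb,\sigma)$ if and only if $X$ is $\Gal(\F_p)$-invariant and $X^{\circ}$ is definable in $(\N,+,\cdot,\sigma^{\circ})$. The theories of these two structures are many-one equivalent. In particular, for computable $\alpha$, the theory of $(\Fb,\sigma)$ is many-one equivalent to true arithmetic.
\end{cor}

\begin{proof}
The group $\Gal(\F_p)$ is abelian, so it acts by automorphisms of $(\Fb,\sigma)$. Moreover, $(\F^{\circ},\sigma^{\circ})$ is definable in $(\N,+,\cdot,\sigma^{\circ})$. This gives the left-to-right implication and one of the reductions.

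For the converse, let $C_m(\bar a,\bar n)$ say that some finite subfield of $\Fb$ containing $\bar a$ has an embedding into $\F^{\circ}$ which sends $\bar a$ to $\bar n$. The operations of $\F^{\circ}$ are arithmetical, so by Lemma \ref{lem.arithmetic} the relation $C_m$ is definable between $\Fb$ and the interpreted copy of $\N$. Every such embedding extends to an isomorphism $\Fb\to\F^{\circ}$, which carries $\sigma$ to $\sigma^{\circ}$. Hence
$$\sigma^{\circ}(n)=n'\quad\iff\quad(\exists a)\;C_2\big((a,\sigma(a)),(n,n')\big).$$
So $(\Fb,\sigma)$ interprets $(\N,+,\cdot,\sigma^{\circ})$, which gives the other reduction. Finally, if $X$ is invariant, then $\bar a\in X$ if and only if $C_m(\bar a,\bar n)$ holds for some $\bar n\in X^{\circ}$.
\end{proof}

Over a proper subfield of $\Fb$, no assumption on the components of the automorphism is needed.

\begin{theorem}\label{thm.subfields}
Let $K$ be a proper subfield of $\Fb$, and let $\tau$ be an automorphism of $K$ of infinite order with $\Fix(\tau)$ infinite. Then $(K,\tau)$ defines its finite sets and interprets $(\N,+,\cdot)$.
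\end{theorem}

\begin{proof}
Since $K\neq\Fb$, there are a prime $\ell$ and $j\geqslant 0$ such that no element of $K$ has degree over $\F_p$ divisible by $\ell^{j+1}$. Put $K':=K$ if $\ell=p$. Otherwise put $K':=K(\zeta)$, where $\zeta$ has order $\ell$. Adjoining $\zeta$ to a finite field gives an extension of degree dividing $\ell-1$, so $K'$ satisfies the same restriction on degrees.

Write $\tau=\varphi^{\beta}|_K$, and put $s:=(\ell-1)\ell^j$ and $\rho:=\varphi^{s\beta}|_{K'}$. Then $(K',\rho)$ is properly periodic, and its orbit sizes are prime to $\ell$. If $\ell\neq p$, then $\rho(\zeta)=\zeta$. By Lemma \ref{lem.additive} or Lemma \ref{lem.norm}, together with Proposition \ref{prop.finite}, $(K',\rho)$ defines its finite sets. If $\ell=p$, this suffices, since $\rho=\tau^s$.

Let $\ell\neq p$, and let $h$ be any monic irreducible factor over $K$ of the $\ell$-th cyclotomic polynomial. Then $(K',\rho)$ is isomorphic over $K$ to $K[X]/(h)$, with $\tau^s$ acting on the coefficients. Translate $\Phi_k$ through this interpretation and restrict it to $K^k$. Add the coefficients of $h$ to the parameters, together with the first order condition that $h$ is such a factor. The instances of the resulting formula are exactly the finite subsets of $K^k$. We conclude by Lemma \ref{lem.arithmetic}.
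\end{proof}

\begin{remark}
No assumption of Theorem \ref{thm.subfields} can be dropped. An infinite subfield of $\Fb$ is perfect, PAC and bounded, so its theory is simple (see \cite{CP}) and does not interpret arithmetic. If $\tau$ has finite order, then $(K,\tau)$ is interpretable with parameters in the field $\Fix(\tau)$. The map $\tau=\varphi$ has a finite fixed field and is definable in the field $K$. For $K=\Fb$, the models of ACFA from \cite{Hr} are counterexamples.
\end{remark}

\subsection{All automorphisms}
Let $q=p^f$ and $e\geqslant 1$. Denote by $\theo(q,e)$ the set of sentences true in $(\overline{\F}_q,\sigma_1,\ldots,\sigma_e)$ for all $\sigma_1,\ldots,\sigma_e\in\Gal(\F_q)$. It does not matter below whether constants for the elements of $\F_q$ are allowed.

\begin{theorem}\label{thm.all}
For every prime power $q$ and every $e\geqslant 1$, the theory $\theo(q,e)$ is $\Pi^1_1$-complete. In particular, it is neither decidable nor recursively axiomatizable, and A$_{q,e}$ fails.
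\end{theorem}

\begin{proof}
The structure $(\overline{\F}_q,\bar\sigma)$ is uniformly computable from $\bar\sigma$, so satisfaction in it is a $\Delta^1_1$ relation of $\bar\sigma$ and the sentence. Hence $\theo(q,e)$ is $\Pi^1_1$. For hardness we use only one automorphism $\sigma=\varphi^{\alpha}$, where $\alpha\in f\Zh$.

\medskip
\noindent\underline{A sentence which guarantees arithmetic}

Let $\theta$ be the sentence
$$(\exists x)\big(\sigma(x)\neq x\big)\;\wedge\;\neg(\exists x)\big(\sigma(x)=x+1\big).$$
We claim that $\theta$ holds if and only if $\alpha\neq 0$ and $\alpha_p=0$. A solution of $\sigma(x)=x+1$ has an orbit of size $p$, so it exists only if $\alpha_p\neq 0$. Conversely, if $\alpha_p\neq 0$, then $\Fix(\sigma)$ has a cyclic extension of degree $p$ whose Galois group is generated by $\sigma$. There $1$ has trace $0$, so Fact \ref{fact.galois}.(3) gives a solution.

If $\theta$ holds, then by Remark \ref{rem.sizes} the structure $(\Fb,\sigma)$ is properly periodic, with orbit sizes prime to $p$. Lemma \ref{lem.additive}, Proposition \ref{prop.finite} and Lemma \ref{lem.arithmetic} give an interpretation of the standard model $(\N,+,\cdot)$. Its formulas do not depend on $\sigma$.

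\medskip
\noindent\underline{An arbitrary predicate}

List the primes different from $p$ as $r_0<r_1<\ldots$. For $\sigma$ satisfying $\theta$, put
$$X_\sigma:=\{i\in\N\;|\;\text{some $\sigma$-orbit has exactly $r_{i+1}$ elements}\}.$$
By Lemma \ref{lem.arithmetic}, $X_\sigma$ is defined in the interpreted copy of $\N$ by a formula which does not depend on $\sigma$. By Remark \ref{rem.sizes}, $i\in X_\sigma$ if and only if $\alpha_{r_{i+1}}\neq 0$.

Given $X\subseteq\N$, put $\alpha_r:=f$ for $r\in\{r_0\}\cup\{r_{i+1}\;|\;i\in X\}$, and $\alpha_r:=0$ for all other primes. Then $\sigma=\varphi^{\alpha}$ belongs to $\Gal(\F_q)$, it satisfies $\theta$, and $X_\sigma=X$.

\medskip
\noindent\underline{The reduction}

We obtain a computable translation $\psi\mapsto\psi^{\ast}$ such that, whenever $\sigma$ satisfies $\theta$,
$$(\Fb,\sigma)\models\psi^{\ast}\quad\iff\quad(\N,+,\cdot,X_\sigma)\models\psi.$$
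Every subset of $\N$ occurs as $X_\sigma$. Therefore $\theta\to\psi^{\ast}$ belongs to $\theo(q,e)$ if and only if $\psi$ holds in $(\N,+,\cdot,X)$ for all $X\subseteq\N$. Fact \ref{fact.pi11} finishes the proof.
\end{proof}

\section{Almost all automorphisms}\label{sec.almost}
The automorphisms in Theorem \ref{thm.main} form a dense set of cardinality continuum. However, for each of them some component $\alpha_\ell$ lies in a fixed countable subset of $\Z_\ell$, so this set is null. Thus our results do not decide AA$_{q,1}$. The natural guess is that a Haar random $\sigma$ gives a model of ACFA. We note that even one instance of this guess has a non-trivial arithmetic consequence. Every model of ACFA contains some $x\neq 1$ with $x^5\sigma(x)=1$.

\begin{prop}
Assume that for almost all $\sigma\in\Gal(\F_2)$ there is $x\in\overline{\F}_2\setminus\{1\}$ with $x^5\sigma(x)=1$. Then the set of $n\in\N$ for which $2^n+5$ is composite has natural density $1$.
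\end{prop}

\begin{proof}
If $x\neq 1$ is a solution, then some power of $x$ is a solution of odd prime order $r$. For $\sigma=\varphi^{\alpha}$, this means that $\alpha$ belongs to
$$U_r:=\{\alpha\in\Zh\;|\;2^{\alpha}\equiv-5\pmod r\}.$$
Each $U_r$ is empty or a coset of an open subgroup. By assumption, the union of these sets has measure $1$. So for every $\varepsilon>0$, some finite union $U=U_{r_1}\cup\ldots\cup U_{r_k}$ has measure greater than $1-\varepsilon$. The set $U\cap\N$ is periodic, and its density equals the measure of $U$. For $n\in U\cap\N$, the number $2^n+5$ is divisible by one of $r_1,\ldots,r_k$, so it is composite when $n$ is large.
\end{proof}

The conclusion is a problem going back to Hooley (\cite{Hooley}). To our knowledge it has been established only conditionally, by J\"arviniemi and Ter\"av\"ainen, under the generalized Riemann hypothesis and a form of the pair correlation conjecture (\cite{JT}).

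\begin{question}
\begin{enumerate}
\item Is $(\Fb,\sigma)$ a model of ACFA for almost all $\sigma$?
\item Assume that $\sigma$ is not a power of $\varphi$ with integer exponent, and that $(\Fb,\sigma)$ is not a model of ACFA. Does $(\Fb,\sigma)$ interpret arithmetic?
\end{enumerate}
\end{question}

\end{document}
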